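\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem*{remark}{Remark}
\newenvironment{reptheorem}[1]
 {\par\medskip\noindent\textbf{Theorem \ref{#1}} (restated).\itshape}{\par\medskip}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathop{\mathbb E}\nolimits}
\newcommand{\one}{\mathbf 1}
\newcommand{\cube}{\{\pm1\}^n}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\eps}{\varepsilon}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\src}{\mathrm{src}}

\title{Nearly Matching Nisan's Generator for\\
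Read-Once Branching Programs in Unknown Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an explicit pseudorandom generator with seed length
$O(\log^2 n\,(\log\log n)^4)$ and error $1/\poly(n)$ for polynomial-width
read-once branching programs that read their $n$ input bits in an unknown order.
The shortest seed known for this class was $O(\log^3 n)$, due to Forbes and Kelley
(FOCS 2018). Agrawal, Gurjar, Korwar and Saxena (SICOMP 2015) asked whether the
unknown-order case can be brought down to the known-order case, where Nisan's
generator has seed length $O(\log^2 n)$. Our result answers this up to a factor
$(\log\log n)^4$. The generator also fools non-oblivious read-once programs of
polynomial size, in which the order depends on the input.

The main tool is algebraic. We construct a distribution on $\cube$ which
satisfies a tail bound for every degree-$d$ multilinear form whose coefficient tensor
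has small width. Its seed length is nearly $d+\log n$, whereas $d$-wise independence
costs $d\log n$. The distribution is a cascade of $\log\log n$ sign-and-hash
maps, and we analyze it by following all the partial traces of the tensor.
\end{abstract}

\section{Introduction}

A \emph{pseudorandom generator} (PRG) with error $\eps$ for a class of functions
$f\colon\cube\to\{0,1\}$ maps a short uniform seed to a string $G\in\cube$ such that
$\abs{\E f(G)-\E f(U)}\le\eps$ for every $f$ in the class, where $U$ is uniform.
The generator is fixed in advance and never looks at $f$. It is thus the boolean
counterpart of a hitting-set in polynomial identity testing.

A basic class of tests is that of \emph{read-once branching programs} (ROBP). They
model computation with small memory and a single look at each random bit. An ROBP
is \emph{oblivious} if it reads the variables in one fixed order, and its width $w$
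is the number of states it can be in at a given time. When the order is known to the
generator, Nisan \cite{Nis92} achieves seed length $O(\log n\cdot\log(nw/\eps))$.
For $w$ and $1/\eps$ polynomial in $n$ this is $O(\log^2n)$, which is still the best
bound for a PRG. (The recently announced equality $\mathsf L=\mathsf{BPL}$ \cite{Ope26}
is a statement about algorithms that see the program, and does not by itself give a
generator.) Nisan's analysis depends on the order, and his generator can fail when
the bits are read in another one \cite{Tzu09}.

The same issue arises for the algebraic version of the model, the read-once oblivious
algebraic branching program (ROABP). Forbes and Shpilka \cite{FS13} gave
hitting-sets of size $n^{O(\log n)}$ for a known order. Agrawal, Gurjar, Korwar and
Saxena \cite{AGKS15} obtained the same size for an unknown order, and asked whether the
boolean gap can be closed too.

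That question has seen steady progress. The first generator for an unknown order had
seed length $(1-\Omega(1))n$ \cite{BPW11}, and the next one $(nw)^{1/2+o(1)}$
\cite{IMZ12}. Polylogarithmic seeds were then found for constant width
\cite{RSV13,SVW14,CHRT18}. Building on \cite{HLV17}, Forbes and Kelley \cite{FK18}
obtained seed length $O(\log^2n\cdot\log(nw/\eps))$ for every width. Their second bound,
$O(w\log(nw/\eps)\log n\log\log n)$, is close to Nisan's when $w$ is constant.
Chen, Lyu, Tal and Wu \cite{CLTW23} reached $O(\log n\cdot\log^2(nw/\eps))$ for programs
that choose the order adaptively. For polynomial width, the best bound we are aware of
has stayed at $O(\log^3n)$.

Our first result lowers the exponent from $3$ to $2$. It holds for general ROBPs,
oblivious or not. The \emph{size} of a program is its number of nodes.

\begin{theorem}\label{thm:prg}
Let $m\ge n\ge4$ and $0<\eps\le1/2$, and put $\ell=\log(m/\eps)$. There is an explicit PRG
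with error $\eps$ for ROBPs of size $m$ on $n$ variables, with seed length
\[
O\bigl(\log n\cdot\ell\cdot\log\ell\cdot(\log\log n)^3\bigr).
\]
\end{theorem}

An oblivious ROBP of width $w$ has size $O(nw)$. A read-once formula of constant
fan-in, over any basis, is computed by an oblivious ROBP of polynomial width in some
order \cite{BPW11}. So we get the following, where the earlier bound for both classes was
$O(\log^3n)$ \cite{FK18}.

\begin{corollary}
There are explicit PRGs with error $1/\poly(n)$ and seed length
$O(\log^2n\,(\log\log n)^4)$ for polynomial-width oblivious ROBPs in unknown order, and for
read-once formulas of constant fan-in over any basis.
\end{corollary}

\begin{remark}
We do not reach $O(\log^2 n)$ exactly. The question of \cite{AGKS15} is answered
only up to the factor $(\log\log n)^4$.
\end{remark}

The generator of \cite{FK18} follows the method of iterated restrictions
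\cite{AW85,GMRTV12}. It has $O(\log n)$ rounds. Each round fixes about half of the
remaining variables to $O(\ell)$-wise independent values, at a cost of $O(\ell\log n)$ bits.
This independence is used only to compute the means of a few polynomials of degree
$O(\ell)$. These polynomials are far from arbitrary, since they come from small algebraic
branching programs. We keep the rounds, and fool just these polynomials with
nearly $O(\ell)$ bits.

Our second result is the tool for this. For a tensor $T\colon[n]^e\to\R$, write
\[
T[x]=\sum_{r\in[n]^e}T(r)\,x_{r_1}x_{r_2}\cdots x_{r_e},
\qquad \norm T^2=\sum_r T(r)^2 .
\]
Call $T$ \emph{diagonal-free} if $T(r)=0$ whenever two entries of $r$ are equal. The
\emph{width} of $T$ is the largest rank, over all $p$, of the matrix with rows
$(r_1,\dots,r_p)$, columns $(r_{p+1},\dots,r_e)$ and entries $T(r)$. For example, take a
multilinear ROABP of width $w$ in any order, and list each monomial in that order. Its
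degree-$e$ part is then $T[x]$ for a diagonal-free $T$ of width at most $(n+1)w$.

\begin{theorem}\label{thm:tail}
Let $W\ge n\ge4$, $d\ge2$ and $0<\eta\le1/2$. Put $L=\lceil\log\log n\rceil$ and
$\Gamma=(4d)^{12d}$. There is an explicit distribution $D$ on $\cube$, with seed length
$O(L^3d\log d+L^2\log(W/\eta))$, such that every diagonal-free tensor $T$ over $[n]$ of
order $1\le e\le d$ and width at most $W$ satisfies
\[
\Pr\Bigl[\,\abs{T[D]}>\frac{\Gamma^{L+1}}{\eta}\,\norm T\Bigr]\le\eta .
\]
\end{theorem}

The factor $\Gamma^{L+1}/\eta$ is large, but it does not depend on $W$, and this is all we
need. Averaging over a small-bias string makes $\norm T$ as small as we like, and the
only price is a larger width. The tail bound thereby turns into an accurate
estimate of the mean.

The distribution $D$ is a cascade of CountSketch maps \cite{CCF02}, with fewer buckets
and more independence at each level. Gradually increasing independence was used for
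hashing in \cite{CRSW11}, for dimension reduction in \cite{KMN11}, and for products of scalar
functions in \cite{GKM15}. The last of these regroups a product by buckets, which is not
possible for a product of matrices. Our analysis of the cascade instead maintains a bound on
all the partial traces of the tensor. One step in it, expanding a product only until
enough small factors have appeared, is borrowed from \cite{FK18}.

\section{Preliminaries}

\subsection{Notation}
We write $[n]=\{1,\dots,n\}$ and $y^+=\max(y,0)$, and take logarithms to base $2$. The
coordinatewise product of two vectors is $x\odot y$. A distribution is \emph{explicit} if a sample
can be computed from its seed in time polynomial in $n$ and the seed length. A function on
$\cube$ is identified with its multilinear extension. So for $x\in\{0,\pm1\}^n$, the value
$f(x)$ is the average of $f$ over all ways to replace the zeros by signs. In particular
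$f(0)=\E f(U)$.

\subsection{Read-Once Branching Programs}
An ROBP is a directed acyclic graph with a start node $\src$, in which one sink $\acc$
is accepting. Every node $v$ other than a sink is labelled by a variable $x_{i(v)}$. It has
two outgoing edges, labelled $+1$ and $-1$, which lead to nodes $v^+$ and $v^-$ (possibly equal).
No variable labels two nodes of the same directed path. An input is accepted if the path it
selects from $\src$ ends at $\acc$. Fixing some variables gives an ROBP of the same size: at a
node labelled by a fixed variable, send both edges to the selected child.

\subsection{Tensors and Trains}
A \emph{tensor} of order $e$ over the alphabet $[N]$ is a function $T\colon[N]^e\to\R$. Its $e$
arguments are its \emph{legs}, and the elements of $[N]$ are \emph{letters}. A tensor of order $0$ is a
scalar. In $T_1\otimes T_2$ the legs of $T_1$ come first. The following properties of the width are
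immediate from the definition.
\begin{itemize}
\item It is subadditive, and the width of $T_1\otimes T_2$ is at most the larger of the two widths.
\item It does not increase if $T(r)$ is multiplied by a product $g_1(r_1)\cdots g_e(r_e)$, or if a
leg is summed against a fixed vector.
\end{itemize}

A \emph{train} of order $e$ and width $W$ over $[N]$ is a family of matrices
$M_{p,r}\in\R^{W_{p-1}\times W_p}$, for $p\in[e]$ and $r\in[N]$, where $W_0=W_e=1$ and all $W_p\le W$.
Its \emph{segments} are the tensors
\[
S(r_{p+1},\dots,r_q)=\bigl(M_{p+1,r_{p+1}}\cdots M_{q,r_q}\bigr)_{\alpha,\alpha'}
\qquad(0\le p<q\le e,\ \alpha\in[W_p],\ \alpha'\in[W_q]).
\]
There are at most $e^2W^2$ of them. The segment with $p=0$ and $q=e$ is \emph{the tensor of the
train}. A segment $S$ can be \emph{cut} after any of its legs:
\begin{equation}\label{eq:cut}
S=\sum_\gamma P_\gamma\otimes Q_\gamma\qquad\text{(at most $W$ terms)},
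\end{equation}
where $P_\gamma$ and $Q_\gamma$ are segments. For a cut after the last leg there is one term, and
$Q_\gamma$ is the scalar $1$. We use the standard orthonormal form of a train \cite{Ose11}.

\begin{lemma}[Normal form]\label{lem:normal}
Let $T$ be diagonal-free, of order $e\ge1$ and width at most $W$, with $\norm T=1$. Then $T$ is the
tensor of a train of width $W$ whose segments are all diagonal-free and have norm at most $1$.
\end{lemma}
\begin{proof}
Let $\mathcal V_p$ be the span of the tensors $T(r_1,\dots,r_p,\cdot)$. It has dimension
$W_p\le W$, and its elements are diagonal-free. Choose an orthonormal basis $(g_{p,\alpha})_\alpha$ of
$\mathcal V_p$, with $g_{0,1}=T$ and $g_{e,1}=1$. Since $g_{p-1,\alpha}(r,\cdot)\in\mathcal V_p$, we can
define $M_{p,r}$ by
$g_{p-1,\alpha}(r,\cdot)=\sum_{\alpha'}(M_{p,r})_{\alpha,\alpha'}\,g_{p,\alpha'}$.
The segments are then $S(r)=\langle g_{p,\alpha}(r,\cdot),g_{q,\alpha'}\rangle$. Such a tensor is
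diagonal-free, and $\sum_rS(r)^2\le\sum_r\norm{g_{p,\alpha}(r,\cdot)}^2=1$.
\end{proof}

\subsection{Standard Tools}
A random $Y\in\cube$ is \emph{$\delta$-biased} if $\abs{\E\prod_{i\in I}Y_i}\le\delta$ for every nonempty
$I\subseteq[n]$.

\begin{fact}[\cite{NN93,AGHP92}]\label{fact:bias}
There are explicit $\delta$-biased distributions with seed length $O(\log(n/\delta))$.
\end{fact}

\begin{fact}[{\cite[Chapter 9]{OD14}}]\label{fact:pz}
Let $g$ be a polynomial of degree at most $q$ in independent uniform signs. Then
$\E g^4\le9^q(\E g^2)^2$. Hence, by the Paley--Zygmund inequality,
$\Pr[\,\abs g\ge\frac12(\E g^2)^{1/2}\,]\ge\frac12\,9^{-q}$.
\end{fact}

For partitions of a $q$-element set, write $\kappa'\le\kappa$ if $\kappa'$ refines $\kappa$. There are at
most $q^q$ partitions.

\begin{fact}[{M\"obius inversion \cite[Chapter 3]{Sta12}}]\label{fact:mobius}
There are integers $\mu(\kappa',\kappa)$, of absolute value at most $q!$, with the following property.
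For any function $\varphi$ on partitions, the function
$\psi(\kappa)=\sum_{\kappa'\le\kappa}\mu(\kappa',\kappa)\varphi(\kappa')$ satisfies
$\varphi(\kappa)=\sum_{\kappa'\le\kappa}\psi(\kappa')$.
\end{fact}

\section{Tail Bound for Tensors of Small Width: Theorem~\ref{thm:tail}}\label{sec:tail}

Throughout this section $d\ge2$ and $\Gamma=(4d)^{12d}$. Given maps $s\colon[N]\to\{\pm1\}$ and
$h\colon[N]\to[R]$, put $G(r,u)=s(r)\one[h(r)=u]$. The \emph{sketch} of a tensor $T$ over $[N]$ is the
tensor over $[R]$ given by
\[
T'(u)=\sum_{r\in[N]^e}T(r)\prod_{i=1}^eG(r_i,u_i).
\]
It describes a substitution of variables:
\begin{equation}\label{eq:subst}
T'[y]=T[x],\qquad\text{where } x_r=s(r)\,y_{h(r)} .
\end{equation}
A train is sketched by setting $M'_{p,u}=\sum_rG(r,u)M_{p,r}$. The segments of the new train are the
sketches of the old segments. We call a random pair $(s,h)$ \emph{$q$-wise independent} if its
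values at any $q$ distinct letters are independent and uniform in $\{\pm1\}\times[R]$.

\medskip\noindent\textbf{Proof Idea.}
We sketch repeatedly, from $n$ letters to about $\sqrt n$ and so on down to $2$, and show that the norm
does not grow much. With $R$ buckets we can afford only about $d/\log R$-wise independence, up to small
factors. So there are two difficulties.

The first is that $\norm{T'}^2$ has degree $2d$ in the signs, which is too high. We write it as a product along
the train, with one factor $I+\Delta$ for each leg. Every $\Delta$ records a collision, and gains a power of
$1/R$. We expand from the left and stop when enough $\Delta$'s have appeared. The part expanded so far has
low degree and is tiny. It can therefore pay for cutting the train, and the rest is a shorter segment.

The second is that the norm alone is not preserved. All legs use the same map, so $T'$ is no
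longer diagonal-free, and diagonals are dangerous: the sketch of the unit tensor $I/\sqrt N$ has norm at least
$\sqrt{N/R}$. We therefore carry along bounds on all the diagonals and partial traces. A trace with few
identifications is estimated together with the norm. A trace with many is reduced to that case by one more cut.

\subsection{Patterns}

\begin{definition}
A \emph{pattern} $\pi$ on a tensor $T$ is a partition of its legs into blocks, each declared \emph{open} or
\emph{closed}, such that every closed block has at least two legs. Give all the legs of each block a common
letter, and sum $T$ over the letters of the closed blocks. The result is a tensor with one leg for each
open block, and $\norm T_\pi$ denotes its norm. We put $c(\pi)=\#\text{legs}-\#\text{blocks}$.
\end{definition}

If $c(\pi)=0$ then $\norm T_\pi=\norm T$. For a matrix, the other two patterns give the norm of the
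diagonal and the absolute value of the trace. There are at most $(2d)^d$ patterns on a tensor of order at most $d$.

A pattern $\pi$ on $T_1\otimes\dots\otimes T_q$ \emph{induces} a pattern $\pi_j$ on $T_j$. Its blocks
are the nonempty intersections of the blocks of $\pi$ with the legs of $T_j$. Such a block is closed exactly
when it is a whole closed block of $\pi$.

\begin{lemma}[Cauchy--Schwarz]\label{lem:cs}
$\norm{T_1\otimes\dots\otimes T_q}_\pi\le\prod_j\norm{T_j}_{\pi_j}$.
\end{lemma}
\begin{proof}
By induction it suffices to take $q=2$. Sum over the closed blocks that lie inside one factor. This leaves
arrays $X_1(u_1,y,z)$ and $X_2(u_2,y,z)$ with $\norm{X_j}=\norm{T_j}_{\pi_j}$. Here $u_j$ indexes the open
blocks inside $T_j$, while $y$ and $z$ index the open and the closed blocks that meet both factors. Then
\[
\sum_{u_1,u_2,y}\Bigl(\sum_zX_1X_2\Bigr)^2\le\sum_y\Bigl(\sum_{u_1,z}X_1^2\Bigr)\Bigl(\sum_{u_2,z}X_2^2\Bigr)
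\le\norm{X_1}^2\norm{X_2}^2.\qedhere
\]
\end{proof}

The next definition is the invariant of the cascade.

\begin{definition}
A tensor $T$ is \emph{$(\beta,\lambda,\xi)$-tame} if $\norm T_\pi\le\beta\lambda^{c(\pi)}+\xi$ for every
pattern $\pi$.
\end{definition}

Tameness is preserved when any of the three parameters is increased. A diagonal-free tensor of norm at
most $1$ is $(1,\lambda,\xi)$-tame for all $\lambda,\xi>0$.

\subsection{A Moment Bound}
In this subsection and the next, $R\ge2$, $\lambda=R^{-1/4}$, $a\ge1$ is an integer, and $(s,h)$ is
$16a$-wise independent.

All our moment computations have the same shape. Take four tensors $T_1,\dots,T_4$ over $[N]$. Some of their legs are
\emph{marked}. The other legs are \emph{joined} in pairs, and the two legs of a pair belong to different tensors.
A \emph{labelling} $r$ gives a letter $r_i$ to every leg $i$, with equal letters on joined legs. Let
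$c_j(r)$ be the number of marked legs of $T_j$, minus the number of distinct letters on these legs. Finally, let
$\mathcal E_1$ and $\mathcal E_2$ be fixed sets of pairs of marked legs, and put
\begin{equation}\label{eq:F}
F(r)=\prod_{i\text{ marked}}s(r_i)\prod_{(i,i')\in\mathcal E_1}\one[r_i\ne r_{i'}]
\prod_{(i,i')\in\mathcal E_2}\one[h(r_i)=h(r_{i'})].
\end{equation}

\begin{lemma}[Moment bound]\label{lem:moment}
Suppose that $T_1,\dots,T_4$ are $(\beta,\lambda,\xi)$-tame of order at most $d$, and that at most $16a$ legs are marked.
Let $g\ge0$ be such that $\abs{\E F(r)}\le R^{-(g-c_j(r))}$ for every labelling $r$ and every $j\in[4]$. Then
\[
\Bigl|\E\sum_rF(r)\,T_1(r)T_2(r)T_3(r)T_4(r)\Bigr|\le\Gamma\,(\beta\lambda^g+\xi)^4 .
\]
\end{lemma}
\begin{proof}
A labelling partitions the marked legs according to their letters. The numbers $c_j(r)$ depend only on this
partition $\kappa$, and we write $c_j(\kappa)$ for them. By $16a$-wise independence the same is true of $\E F(r)$.
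Call this mean $\varphi(\kappa)$, and put $\varphi(\kappa)=0$ if $\kappa$ arises from no labelling. Because of the signs,
$\varphi(\kappa)=0$ unless every block of $\kappa$ has even size.

With $\psi$ as in Fact~\ref{fact:mobius}, the expectation to be bounded equals
\[
\sum_\kappa\psi(\kappa)X(\kappa),\qquad\text{where }
X(\kappa)=\sum_{r\text{ constant on the blocks of }\kappa}T_1(r)T_2(r)T_3(r)T_4(r).
\]
Suppose $\psi(\kappa)\ne0$. Then $\kappa$ has a refinement with even blocks, so its own blocks are even.
These blocks and the joined pairs, all declared closed, form a pattern on $T_1\otimes\dots\otimes T_4$.
The pattern it induces on $T_j$ has $c=c_j(\kappa)$, since joined legs become singletons. By Lemma~\ref{lem:cs},
\[
\abs{X(\kappa)}\le\prod_{j=1}^4\bigl(\beta\lambda^{c_j(\kappa)}+\xi\bigr).
\]
If $\kappa'\le\kappa$ then $c_j(\kappa')\le c_j(\kappa)$. The hypothesis and $\abs\varphi\le1$ therefore give
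\[
\abs{\varphi(\kappa')}\le\min_jR^{-(g-c_j(\kappa))^+}\le\prod_{j=1}^4\lambda^{(g-c_j(\kappa))^+}.
\]
For every $c\ge0$ we have $\lambda^{(g-c)^+}(\beta\lambda^c+\xi)\le\beta\lambda^g+\xi$. Hence
$\abs{\varphi(\kappa')X(\kappa)}\le(\beta\lambda^g+\xi)^4$. There are at most $4d$ marked legs, so
$\sum_{\kappa}\sum_{\kappa'\le\kappa}\abs{\mu(\kappa',\kappa)}\le(4d)^{12d}=\Gamma$. The bound follows.
\end{proof}

\subsection{One Level of the Cascade}
We now show that a sketch keeps all the segments of a train tame. The width affects only the additive
error. This is the reason that the threshold in Theorem~\ref{thm:tail} is free of $W$.

\begin{lemma}[One level]\label{lem:level}
Let $0<\eta\le 1$, $\beta\ge\Gamma W/\eta$ and $\beta\lambda^a\le\xi\le\beta^{-5}$. Consider a train over $[N]$ of order at most $d$
and width $W$, in which each segment $S$ is $(\beta_S,\lambda,\xi)$-tame for some $1\le\beta_S\le\beta$.
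Then there are random variables $\beta'_S\ge\beta_S$, determined by $(s,h)$, with $\E\beta'_S\le\Gamma\beta_S$,
such that the following implication holds with probability at least $1-\eta$:
\begin{quote}
if $\beta'_S\le\beta$ for all segments $S$, then every sketch $S'$ is $(\beta'_S,\lambda,\beta^5\xi)$-tame.
\end{quote}
\end{lemma}
\begin{proof}
In Steps 1--3 we fix a segment $S$ and a pattern $\pi$ with $c:=c(\pi)\le a$.

\emph{Step 1: the expansion.}
Call a leg \emph{ordinary} if it is a block by itself, and \emph{special} otherwise. There are at most $2c\le2a$
special legs. Let $\mathcal O$ be the set of ordinary legs. We have
\[
\norm{S'}_\pi^2=\sum_{u,u'}S'(u)S'(u'),
\]
where $u$ and $u'$ are constant on the blocks of $\pi$ and agree on the open blocks. These conditions define a pattern
$\pi^{(2)}$ on $S'\otimes S'$ in which all blocks are closed. Substitute the definition of $S'$. At an ordinary leg $i$,
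the sum over $u_i=u'_i$ produces the entry $K(r_i,r'_i)$ of the matrix
\[
K=GG^{\top}=I+\Delta,\qquad \Delta(r,r')=s(r)s(r')\,\one[r\ne r']\,\one[h(r)=h(r')].
\]
Thus
\begin{equation}\label{eq:ladder}
\norm{S'}_\pi^2=\sum_{r,r'}S(r)S(r')\,\Psi(r,r')\prod_{i\in\mathcal O}K(r_i,r'_i).
\end{equation}
Here $\Psi$ is the product of $s(r_i)s(r'_i)$ over the special legs, times the indicator that the values
$h(r_i),h(r'_i)$ on the special legs satisfy the equalities of $\pi^{(2)}$.

Multiply out the factors $I+\Delta$ from left to right, and stop in a term once $\Delta$ has been chosen $2a$ times. This gives
\[
\norm{S'}_\pi^2=\sum_{J\subseteq\mathcal O,\ \abs J\le2a}Z_J ,
\]
where $Z_J$ is obtained from \eqref{eq:ladder} as follows. The factor at an ordinary leg $i$ becomes $\Delta$ if $i\in J$.
It stays $K$ if $\abs J=2a$ and $i>\max J$. In all other cases it becomes $I$.

\emph{Step 2: the terms with $\abs J<2a$.}
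The square $Z_J^2$ is a sum as in Lemma~\ref{lem:moment}, over four copies of $S$. In each copy the marked legs are the special
legs and those of $J$, so at most $16a$ legs are marked. The factors $I$ join the other legs.

We check the hypothesis with $g=c$. Let there be $q$ special legs. They form $q-c$ blocks of $\pi$. In the $j$-th copy they carry
at least $q-c_j(r)$ distinct letters. For $F(r)\ne0$, the hash values of these letters must be constant on each of the $q-c$ blocks.
This has probability at most $R^{q-c}/R^{q-c_j(r)}=R^{-(c-c_j(r))}$, as required. Therefore
\begin{equation}\label{eq:short}
\E\abs{Z_J}\le(\E Z_J^2)^{1/2}\le\Gamma^{1/2}(\beta_S\lambda^c+\xi)^2 .
\end{equation}

\emph{Step 3: the terms with $\abs J=2a$.}
Let $p=\max J$, and cut $S$ after leg $p$ as in \eqref{eq:cut}. Define a tensor $H_{\gamma\gamma'}$ over $[R]$, with two legs
$u_i,u'_i$ for each special leg $i\le p$, by
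\[
H_{\gamma\gamma'}(u,u')=\sum_{r,r'\in[N]^p}P_\gamma(r)P_{\gamma'}(r')
\prod_{i\in J}\Delta(r_i,r'_i)\prod_{\substack{i\in\mathcal O\setminus J\\ i\le p}}I(r_i,r'_i)
\prod_{\substack{i\text{ special}\\ i\le p}}G(r_i,u_i)G(r'_i,u'_i).
\]
The legs after $p$ were left untouched in $Z_J$, so they reassemble into the sketches $Q'_\gamma$ and $Q'_{\gamma'}$.
More precisely, delete from $\pi^{(2)}$ the blocks of the ordinary legs $i\le p$. What remains is a pattern on
$H_{\gamma\gamma'}\otimes Q'_\gamma\otimes Q'_{\gamma'}$ with only closed blocks. The number $Z_J$ is the sum, over $\gamma$ and $\gamma'$,
of the resulting scalars. Let $\sigma,\sigma_1,\sigma_2$ be the induced patterns, which depend only on $\pi$ and $J$.
By Lemma~\ref{lem:cs},
\begin{equation}\label{eq:long}
\abs{Z_J}\le\sum_{\gamma,\gamma'}\norm{H_{\gamma\gamma'}}_\sigma\,\norm{Q'_\gamma}_{\sigma_1}\,\norm{Q'_{\gamma'}}_{\sigma_2}.
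\end{equation}

The square $\norm{H_{\gamma\gamma'}}_\sigma^2$ is again a sum as in Lemma~\ref{lem:moment}, now over
$P_\gamma,P_{\gamma'},P_\gamma,P_{\gamma'}$. The marked legs are those of $J$ and the special legs up to $p$, at most $16a$ in all.
Summing over the $u$'s only imposes equalities between hash values, so the random factor has the form \eqref{eq:F}.

We check the hypothesis with $g=a$. The legs $J$ of the $j$-th tensor carry at least $2a-c_j(r)$ distinct letters. For $F(r)\ne0$, each
of these letters must have the same hash value as some prescribed \emph{different} letter. These requirements form a graph on at least
$2a-c_j(r)$ letters, with no loops and no isolated vertices. Its number of components is at most half its number of vertices.
So the requirements hold with probability at most $R^{-(2a-c_j(r))/2}\le R^{-(a-c_j(r))}$. As $\beta\lambda^a\le\xi$, we get
\begin{equation}\label{eq:H}
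\E\norm{H_{\gamma\gamma'}}_\sigma\le\Gamma^{1/2}(\beta\lambda^a+\xi)^2\le4\Gamma^{1/2}\xi^2 .
\end{equation}

\emph{Step 4: the random variables.}
For each segment $S$ define $\theta_S\ge1$ by
\[
\theta_S^2=1+\sum_{\pi:\,c(\pi)\le a}\ \sum_{\abs J<2a}\frac{\abs{Z_J}}{(\beta_S\lambda^{c(\pi)}+\xi)^2},
\]
and put $\beta'_S=\theta_S\beta_S$. There are at most $(2d)^d2^d=(4d)^d$ pairs $(\pi,J)$. By \eqref{eq:short},
$\E\theta_S^2\le1+(4d)^{7d}\le\Gamma$, and so $\E\beta'_S\le\Gamma\beta_S$.

Let $\Xi$ be the sum of $\norm{H_{\gamma\gamma'}}_\sigma$ over all the choices of $S,\pi,J,\gamma,\gamma'$ in Step 3. By \eqref{eq:H},
\[
\E\Xi\le d^2W^2\cdot(4d)^d\cdot W^2\cdot4\Gamma^{1/2}\xi^2\le\Gamma W^4\xi^2 .
\]
By Markov's inequality, $\Xi\le\beta^4\xi^2$ with probability at least $1-\eta$. From now on assume this, and assume that all
$\beta'_S\le\beta$. Then also all $\theta_S\le\beta$.

\emph{Step 5: induction on the order of the segment.}
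We prove that
\begin{align}
\norm{S'}_\pi&\le\beta'_S\lambda^{c(\pi)}+3\beta^3\xi&&\text{if }c(\pi)\le a,\label{eq:few}\\
\norm{S'}_\pi&\le\beta^5\xi&&\text{if }c(\pi)>a.\label{eq:many}
\end{align}
Together these give the asserted tameness. Assume them for all segments of smaller order than $S$. Since $\beta^5\xi\le1$,
the sketches of those segments have norm at most $2\beta$ under every pattern. So does the scalar $1$.

Let $c=c(\pi)\le a$. Each $Q_\gamma$ in \eqref{eq:long} has smaller order than $S$. Hence
\[
\norm{S'}_\pi^2\le\theta_S^2(\beta_S\lambda^c+\xi)^2+(2\beta)^2\,\Xi\le(\beta'_S\lambda^c+\beta\xi)^2+4\beta^6\xi^2,
\]
which gives \eqref{eq:few}.

Let $c(\pi)>a$. Consider the pattern induced on the first $p$ legs. Its value of $c$ is $0$ for $p=1$, and it grows by at most
$1$ with each further leg. So it equals $a$ for some $p$ smaller than the order of $S$. Cut there, to get
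$S'=\sum_\gamma P'_\gamma\otimes Q'_\gamma$. By \eqref{eq:few}, the induced norm of $P'_\gamma$ is at most
$\beta\lambda^a+3\beta^3\xi\le4\beta^3\xi$. The induced norm of $Q'_\gamma$ is at most $2\beta$. By Lemma~\ref{lem:cs},
$\norm{S'}_\pi\le8W\beta^4\xi\le\beta^5\xi$, which is \eqref{eq:many}.
\end{proof}

\subsection{The Cascade}

\begin{construction}\label{con:cascade}
Given $n,d,W,\eta$, let $L=\lceil\log\log n\rceil$ and $R_j=2^{2^{L-j}}$ for $0\le j\le L$. Thus $R_0\ge n\ge R_1$,
$R_{j-1}=R_j^2$ and $R_L=2$. Put
\[
\beta=\frac{3L\,d^2W^2\,\Gamma^L}{\eta},\qquad a_j=\Bigl\lceil\frac{4(5L+1)\log\beta}{\log R_j}\Bigr\rceil .
\]
For each $j\in[L]$ independently, choose a $16a_j$-wise independent pair
$(s_j,h_j)\colon[R_{j-1}]\to\{\pm1\}\times[R_j]$. The output is
\[
D_i=s_1(i)\cdot s_2\bigl(h_1(i)\bigr)\cdot s_3\bigl(h_2(h_1(i))\bigr)\cdots s_L\bigl(h_{L-1}(\cdots h_1(i))\bigr),\qquad i\in[n].
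\]
\end{construction}

\begin{reptheorem}{thm:tail}
Let $W\ge n\ge4$, $d\ge2$ and $0<\eta\le1/2$. The distribution $D$ of Construction~\ref{con:cascade} is explicit and has seed length
$O(L^3d\log d+L^2\log(W/\eta))$. Every diagonal-free $T$ over $[n]$ of order $1\le e\le d$ and width at most $W$ satisfies
$\Pr[\,\abs{T[D]}>\Gamma^{L+1}\norm T/\eta\,]\le\eta$.
\end{reptheorem}
\begin{proof}
To sample $(s_j,h_j)$, take a random polynomial of degree less than $16a_j$ over the field with $R_{j-1}$ elements, and keep
$1+\log R_j$ bits of each value. This uses $32a_j\log R_j=O(L\log\beta)$ random bits, since $R_j\le\beta$. The total is
$O(L^2\log\beta)$, which is the stated seed length.

We may assume $\norm T=1$. Extend $T$ by zeros to the alphabet $[R_0]$, and take the train of Lemma~\ref{lem:normal}. Write $S^{(j)}$ for
the segment $S$ after the first $j$ sketches. Put $\lambda_j=R_j^{-1/4}$ and $\xi_j=\beta^{-5(L-j)}$. Then $\lambda_j$ increases with $j$, and
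for $j\in[L]$ we have $\beta\lambda_j^{a_j}\le\xi_0\le\xi_{j-1}\le\beta^{-5}$.

Start with $\beta^{(0)}_S=1$. We maintain that, unless a failure has occurred, each $S^{(j)}$ is
$(\beta_S^{(j)},\lambda_j,\xi_j)$-tame with $1\le\beta_S^{(j)}\le\beta$. This is true for $j=0$. At level $j$, condition on the earlier levels.
If one of them failed, put all $\beta_S^{(j)}=0$. Otherwise apply Lemma~\ref{lem:level} with $\lambda_j$, $\xi_{j-1}$, $a_j$ and failure
probability $\eta/(3L)$, and let $\beta^{(j)}_S$ be the variables it provides. Level $j$ \emph{fails} if the implication of the lemma is false, or if some
$\beta_S^{(j)}$ exceeds $\beta$.

By induction $\E\beta_S^{(j)}\le\Gamma^j$. So the second kind of failure has probability at most $d^2W^2\Gamma^L/\beta=\eta/(3L)$ at each level.
Altogether a failure occurs with probability at most $2\eta/3$. For the single segment $T$, Markov's inequality gives
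$\beta_T^{(L)}\le3\Gamma^L/\eta$ except with probability $\eta/3$. Outside these events,
\[
\norm{T^{(L)}}\le\beta_T^{(L)}+\xi_L\le4\Gamma^L/\eta .
\]
By \eqref{eq:subst}, $T[D]=T^{(L)}[(1,1)]$. This is the sum of the $2^e$ entries of $T^{(L)}$. Hence
$\abs{T[D]}\le2^{d/2}\cdot4\Gamma^L/\eta\le\Gamma^{L+1}/\eta$.
\end{proof}

\section{Generator for ROBP: Theorem~\ref{thm:prg}}\label{sec:prg}

We first pass from the tail bound to estimates for the means of forms and of their squares. Next we write an ROBP in terms of
such forms. The generator is then assembled in rounds, as in \cite{FK18}. We keep the notation $L=\lceil\log\log n\rceil$.

\subsection{From Tails to Means}

\begin{lemma}[Means]\label{lem:mean}
Let $W\ge n\ge4$, $d\ge2$ and $0<\delta,\eta\le1/2$. There are explicit independent $D,Y\in\cube$, with total seed length
$O(L^3d\log d+L^2\log(W/(\delta\eta)))$, such that every diagonal-free $T$ over $[n]$ of order $1\le e\le d$ and width at most $W$ satisfies
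\[
\Pr_D\bigl[\,\abs{\E_YT[D\odot Y]}>\delta\norm T\,\bigr]\le\eta .
\]
\end{lemma}
\begin{proof}
Put $t=\Gamma^{L+1}/\eta$, where $\Gamma=(4d)^{12d}$. Let $Y$ be $(\delta/t)$-biased, with seed length
$y=O(\log(nt/\delta))$. Only now choose $D$, from Theorem~\ref{thm:tail} with width $2^yW$. There is no circularity,
because $t$ does not depend on the width. Since $y=O(Ld\log d+\log(n/(\delta\eta)))$, the seed length is as stated.

Define $\widetilde T(r)=T(r)\,\E[Y_{r_1}\cdots Y_{r_e}]$, so that $\E_YT[D\odot Y]=\widetilde T[D]$. This tensor is diagonal-free.
It is an average of $2^y$ tensors of width at most $W$, so its width is at most $2^yW$. On the support of $T$ the letters
$r_1,\dots,r_e$ are distinct, and so $\norm{\widetilde T}\le(\delta/t)\norm T$. Apply Theorem~\ref{thm:tail} to $\widetilde T$.
\end{proof}

We also need the mean of $T[x]^2$. The tensor $T\otimes T$ has small width, but it is not diagonal-free. We get around this by writing
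the square as an average of products of two forms in disjoint variables.

\begin{lemma}[Squares]\label{lem:square}
Let $W\ge n\ge4$ and $k\ge2$. There are explicit independent $D,Y\in\cube$, with total seed length $O(L^3k\log k+L^2\log W)$, such that
the following hold for every diagonal-free $T$ over $[n]$ with width at most $W$ and $\norm T\le1$.
\begin{enumerate}
\item[(a)] If $T$ has order $1\le e\le k$, then $\Pr_D\bigl[\,\abs{\E_YT[D\odot Y]}>2^{-k}/k\,\bigr]\le2^{-k}/k$.
\item[(b)] If $T$ has order $k$, then $\Pr_D\bigl[\,\E_YT[D\odot Y]^2>\E_UT[U]^2+2^{-k}\,\bigr]\le2^{-k}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:mean} with $d=2k$, $\eta=2^{-12k}$ and $\delta=2^{-13k-1}/(9^kk!)$. The seed length and part (a) follow at once.

For (b), let $U$ and $V$ be independent and uniform in $\cube$, and define
\[
\Phi_{U,V}(x)=T\bigl[U+(1+V)\odot x\bigr]\cdot T\bigl[U+(1-V)\odot x\bigr]-T[U]^2 .
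\]
Fix $x\in\cube$. The two numbers $U_i+(1\pm V_i)x_i$ each have mean $x_i$, and their product has mean $1=x_i^2$.
Different coordinates are independent, and $T[\cdot]$ is multilinear. Hence
\[
\E_{U,V}\Phi_{U,V}(x)=T[x]^2-\E_UT[U]^2 .
\]
Put $\Phi(D,U,V)=\E_Y\Phi_{U,V}(D\odot Y)$. We have to show that $\E_{U,V}\Phi\le2^{-k}$ for most $D$.

For $I\subseteq[k]$, let $T_I$ be obtained from $T$ by summing the legs outside $I$ against $U$. Put
$T_I^\pm(r)=T_I(r)\prod_{i\in I}(1\pm V_{r_i})$. Multiplying out,
\[
\Phi_{U,V}(x)=\sum_{(I,I')\ne(\emptyset,\emptyset)}\bigl(T_I^+\otimes T_{I'}^-\bigr)[x].
\]
Each tensor in this sum has order between $1$ and $2k$, and width at most $W$. It is diagonal-free, because both factors are, and because the first
factor involves only letters $r$ with $V_r=1$ and the second only letters with $V_r=-1$. The norms of these tensors add up to at most
\[
X(U)=\Bigl(\sum_I2^{\abs I}\norm{T_I}\Bigr)^2 .
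\]
A monomial arises from at most $k!$ orderings of its variables, so $\E_U\norm{T_I}^2\le k!$ by Cauchy--Schwarz. By the triangle inequality in $L_2$,
$\E X\le9^kk!$. Thus $\Pr[\delta X>2^{-k-1}]\le\eta$. For fixed $U$ and $V$, Lemma~\ref{lem:mean} and a union bound give
$\Pr_D[\abs\Phi>\delta X]\le4^k\eta$. Therefore
\[
\Pr_{D,U,V}\bigl[\abs\Phi>2^{-k-1}\bigr]\le(4^k+1)\eta .
\]
For fixed $D$, the quantity $\Phi$ is a polynomial of degree at most $2k$ in $(U,V)$. If $\E_{U,V}\Phi>2^{-k}$, then Fact~\ref{fact:pz} shows that
$\abs\Phi>2^{-k-1}$ with probability at least $81^{-k}/2$ over $(U,V)$. So the probability of such a $D$ is at most
$2\cdot81^k(4^k+1)\eta\le2^{11k}\eta=2^{-k}$.
\end{proof}

\subsection{The Tensors of a Program}
Fix an ROBP of size $m$ that computes $f$. Let $A(x)$ be the $m\times m$ matrix that gives weight $(1\pm x_{i(v)})/2$ to the edge from $v$ to $v^\pm$,
with the weights of parallel edges added. Write $A(x)=A(0)+B(x)$, where $B(x)=\sum_ix_iB_i$. The graph is acyclic, so we can define
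\[
P(x)=(I-A(x))^{-1}=\sum_{t\ge0}A(x)^t,\qquad P=P(0).
\]
The entry $P(x)_{u,v}$ is multilinear, since the program is read-once. On $\cube$ it indicates whether the computation started at $u$ visits $v$.
In particular it lies in $[0,1]$ on $[-1,1]^n$, and $f(x)=P(x)_{\src,\acc}$. For $e\ge1$ and a node $v$, put
\[
F_{e,v}(r_1,\dots,r_e)=\bigl(PB_{r_1}PB_{r_2}\cdots PB_{r_e}P\bigr)_{\src,v}.
\]
Part (c) below is the decomposition of \cite{FK18}, which \cite{CLTW23} extended to adaptive orders, written with matrices.

\begin{lemma}[Decomposition]\label{lem:decomp}
\leavevmode
\begin{enumerate}
\item[(a)] $F_{e,v}$ is diagonal-free and has width at most $m$. Moreover $\E F_{e,v}[U]^2\le1$.
\item[(b)] $\norm{F_{e,v}}\le1$.
\item[(c)] For every $k\ge1$ there are functions $g_v\colon[-1,1]^n\to[-1,1]$ such that
\[
f(x)=f(0)+\sum_{e=1}^{k-1}F_{e,\acc}[x]+\sum_vF_{k,v}[x]\,g_v(x).
\]
\end{enumerate}
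\end{lemma}
\begin{proof}
Expand the matrix product over paths. A term of $F_{e,v}(r)$ is a path from $\src$ to $v$, together with $e$ of its edges that read
$x_{r_1},\dots,x_{r_e}$ in this order. The weight of the term is $2^{-\text{length}}$ times the product of the labels of the chosen edges.

(a) No path reads a variable twice, so $F_{e,v}$ is diagonal-free. The width bound is clear from the matrix product. We have
\begin{equation}\label{eq:resolvent}
P(x)=P+PB(x)P(x).
\end{equation}
Iterating this identity shows that $F_{e,v}[x]$ is the degree-$e$ part of $P(x)_{\src,v}$. Parseval's identity gives $\E F_{e,v}[U]^2\le1$.

(b) Making $v$ a sink does not change $F_{e,v}$, so assume that it is one. Run the program on a uniform input. Let $i_1,\dots,i_\tau$ be the indices
read and $z_1,\dots,z_\tau$ the values found. The values $z_1,\dots,z_{t-1}$ determine whether $t\le\tau$, and if so they determine $i_t$. The value $z_t$ is then a fresh uniform sign.
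For a tensor $T$ of order $e$, put
\[
X_T(t)=\sum_{t_1<\dots<t_e\le\min(t,\tau)}T(i_{t_1},\dots,i_{t_e})\,z_{t_1}\cdots z_{t_e}.
\]
For $e=0$ this is the constant $T$. For $e\ge1$ it is a martingale that starts at $0$, with increment $z_tX_{T(\cdot,i_t)}(t-1)$ at a step $t\le\tau$.

We claim that $\E X_T(\tau)^2\le\norm T^2$, by induction on $e$. The case $e=0$ is trivial. Let $\tau_i$ be the number of steps made before $x_i$ is read, and
let $\tau_i=\tau$ if it is never read. This is a stopping time, and $\tau_i\le\tau\le n$. The increments are orthogonal and each index is read at most once. So, by optional stopping,
\[
\E X_T(\tau)^2\le\sum_i\E X_{T(\cdot,i)}(\tau_i)^2\le\sum_i\E X_{T(\cdot,i)}(\tau)^2\le\sum_i\norm{T(\cdot,i)}^2=\norm T^2 .
\]
A path from $\src$ is followed with probability $2^{-\text{length}}$. The path expansion therefore says that
\[
\langle T,F_{e,v}\rangle=\E\bigl[\one[\text{the run ends at }v]\cdot X_T(\tau)\bigr]\le\norm T .
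\]
Taking $T=F_{e,v}$ proves (b).

(c) Iterating \eqref{eq:resolvent} gives
\[
P(x)=\sum_{e=0}^{k-1}(PB(x))^eP+(PB(x))^kP\,\bigl(I+B(x)P(x)\bigr).
\]
Take the entry $(\src,\acc)$, and let $g_v(x)=(I+B(x)P(x))_{v,\acc}$. If $v$ is a sink then $g_v$ is $0$ or $1$. Otherwise
$g_v(x)=\frac12x_{i(v)}\bigl(P(x)_{v^+,\acc}-P(x)_{v^-,\acc}\bigr)$. In both cases $\abs{g_v}\le1$ on $[-1,1]^n$.
\end{proof}

\subsection{One Round}
Fix $k\ge2$ and $m\ge n$. Take $D$ and $Y$ from Lemma~\ref{lem:square} with $W=m$. Independently take a $2^{-k}$-biased $Z\in\cube$, and put
$z=(1+Z)/2\in\{0,1\}^n$. For a set $I\subseteq[n]$ of size $k$, expanding $\prod_{i\in I}(1\pm Z_i)/2$ shows that
\begin{equation}\label{eq:mask}
\Pr[z_i=1\text{ for all }i\in I]\le2^{1-k},\qquad\Pr[z_i=0\text{ for all }i\in I]\le2^{1-k}.
\end{equation}
One round is the partial assignment
\[
X=z\odot D\odot Y\in\{0,\pm1\}^n ,
\]
in which a zero stands for a variable that is left free.

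\begin{lemma}[One round]\label{lem:round}
If $f$ is computed by an ROBP of size $m$, then $\abs{\E f(X)-f(0)}\le5m\,2^{-k/2}$.
\end{lemma}
\begin{proof}
Fix $z$. Multiplying $F_{e,v}(r)$ by $z_{r_1}\cdots z_{r_e}$ gives a tensor whose form is $F_{e,v}[z\odot x]$. By Lemma~\ref{lem:decomp}, this tensor is
diagonal-free, has width at most $m$, and has norm at most $1$. Put $\nu_v(z)=\E_UF_{k,v}[z\odot U]^2$. By Lemma~\ref{lem:square}, except with probability
$(m+1)2^{-k}$ over $D$, we have
\[
\sum_{e=1}^{k-1}\bigl|\E_YF_{e,\acc}[X]\bigr|\le2^{-k}
\qquad\text{and}\qquad
\E_YF_{k,v}[X]^2\le\nu_v(z)+2^{-k}\quad\text{for all }v.
\]
For such a $D$, Lemma~\ref{lem:decomp}(c) and Cauchy--Schwarz give
\[
\abs{\E_Yf(X)-f(0)}\le2^{-k}+\sum_v\bigl(\nu_v(z)+2^{-k}\bigr)^{1/2}.
\]
For the other values of $D$ the left side is at most $1$, because $f$ takes values in $[0,1]$.

Now average over $z$. The number $\nu_v(z)$ is the sum of the squared coefficients of those monomials of $F_{k,v}[x]$ on which $z$ is all ones.
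By \eqref{eq:mask} and Lemma~\ref{lem:decomp}(a), $\E\nu_v(z)\le2^{1-k}$. By the concavity of the square root, the total error is at most
$(m+2)2^{-k}+m(3\cdot2^{-k})^{1/2}\le5m\,2^{-k/2}$.
\end{proof}

\subsection{The Generator}

\begin{construction}\label{con:prg}
Let $q=2\lceil\log n\rceil+2$ and $k=2\lceil\log((5mq+2)/\eps)\rceil$. Take $q$ independent rounds $X^{(1)},\dots,X^{(q)}$ and an independent
$2^{-k}$-biased string $X^{(q+1)}\in\cube$. The $i$-th output bit $G_i$ is the first nonzero number among $X_i^{(1)},\dots,X_i^{(q+1)}$.
\end{construction}

\begin{reptheorem}{thm:prg}
Let $m\ge n\ge4$, $0<\eps\le1/2$ and $\ell=\log(m/\eps)$. Construction~\ref{con:prg} is an explicit PRG with error $\eps$ for ROBPs of size $m$.
Its seed length is $O(\log n\cdot\ell\cdot\log\ell\cdot(\log\log n)^3)$.
\end{reptheorem}
\begin{proof}
We have $k=O(\ell)$. By Lemma~\ref{lem:square} and Fact~\ref{fact:bias}, one round uses $O(L^3\ell\log\ell)$ bits, and the last string uses $O(\ell)$.
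There are $O(\log n)$ rounds, which gives the seed length.

Let $G^{(j)}\in\{0,\pm1\}^n$ be the partial assignment made by the first $j$ rounds, so that $G^{(0)}=0$. Condition on $G^{(j-1)}$, and let $f'$ be the
corresponding restriction of $f$. It has an ROBP of size $m$. Also $f(G^{(j-1)})=f'(0)$ and $f(G^{(j)})=f'(X^{(j)})$. Applying Lemma~\ref{lem:round} to each round, we get
\[
\abs{\E f(G^{(q)})-f(0)}\le5mq\,2^{-k/2}.
\]
By \eqref{eq:mask}, the probability that $G^{(q)}$ has at least $k$ zeros is at most $n^k2^{(1-k)q}\le2^{-k}$. If it has fewer, the restricted function depends on fewer
than $k$ variables. Its Fourier coefficients then have total absolute value at most $2^{k/2}$, so $X^{(q+1)}$ fools it with error $2^{-k/2}$. Altogether,
\[
\abs{\E f(G)-\E f(U)}\le(5mq+2)\,2^{-k/2}\le\eps.\qedhere
\]
\end{proof}

\section{Discussion}

The remaining problem from \cite{AGKS15} is to remove the factor $(\log\log n)^4$. One factor $\log\log n$ counts the levels of the cascade.
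The others come from the loss $\Gamma$ in Lemma~\ref{lem:moment}, and from the way the two parameters of tameness grow from level to level.
A sharper count of partitions may remove some of these. Reaching $O(\log^2n)$ seems to need a further idea, such as sharing a cascade between several rounds.

Theorem~\ref{thm:tail} makes no reference to branching programs. It can replace bounded independence wherever the polynomials that matter have coefficient
tensors of small width and bounded norm. Lemma~\ref{lem:square} shows that certain products of such polynomials can be handled as well. It would be interesting to
find a counterpart of Lemma~\ref{lem:decomp}(c) for the product of two ROBPs in different orders, as a step towards programs that read each variable twice.

Finally, the proof treats the boolean program through its algebraic structure, namely a low rank at every cut. In \cite{AGKS15} a low rank is used to
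keep a basis small. Here it is used to keep a norm small. We do not know whether a single argument can give both results.

\end{document}
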